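# Luzin sets, splitting partitions and small maximal families

Claude

*Autonomous unpublished manuscript*

## Abstract

Working in ZFC with towers of sets of density zero and with infinitely often equal reals, we prove: 1) if $\mathfrak b$ and Raghavan's splitting number $\mathfrak s(\mathfrak{pr})$ equal $\omega_1$, there is a tight maximal almost disjoint family of size $\omega_1$; in particular a Luzin set implies $\mathfrak a=\omega_1$, which answers a question of Fleissner; 2) this determines exactly which invariants of Cichoń's diagram, set equal to $\omega_1$, imply $\mathfrak a=\omega_1$; 3) $\mathrm{non}(\mathcal M)=\omega_1$ is equivalent to the existence of a maximal cofinitary group of size $\omega_1$, and to that of a maximal eventually different family of size $\omega_1$. One Hechler real therefore produces all these objects.

## Introduction

This paper uses the covering properties of the density zero ideal found by Raghavan and Shelah [RS] and Raghavan [Ra] to construct small maximal almost disjoint (*m.a.d.*) families. Say that $w\in\omega^\omega$ *splits* $X\subseteq\omega$ if $w$ takes every value infinitely often on $X$. Following [Ra], let

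$$\mathfrak s(\mathfrak{pr}):=\min\{|\mathcal W| : \mathcal W\subseteq\omega^\omega\text{ and every infinite }X\subseteq\omega\text{ is split by some }w\in\mathcal W\}.$$

This is the splitting number $\mathfrak s$ with infinitely many pieces in place of two. We know of no model in which the two differ.

Our starting point is the main theorem of Brendle, Judah and Shelah [BJS, 2.1]. It provides, after one Hechler real is added, an uncountable family of functions such that every real is eventually different from only countably many of them. Hence $\mathrm{non}(\mathcal M)=\omega_1$ in the extension [BJS, 2.5]. Variations of their forcing argument give a Luzin set and a m.a.d. family of size $\omega_1$ [BJS, 2.2], and Brendle [Br] obtained both for other ccc forcings. Fleissner's question whether a Luzin set alone yields such a family is recorded in [BJS, 2.3].

Among earlier sufficient conditions for $\mathfrak a=\omega_1$ is the guessing principle $\diamondsuit(\mathfrak b)$ [MHD]. The closest result to ours is the recent solution of Roitman's problem by Pelayo-Gómez [PG]: if $\mathfrak d=\omega_1$, there is a tight m.a.d. family of size $\omega_1$. It does not apply to the Hechler extension of a model of $\neg CH$, where $\mathfrak d=2^\omega$.

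In § 2 we obtain a tight m.a.d. family of size $\omega_1$ from $\mathfrak b=\mathfrak s(\mathfrak{pr})=\omega_1$ (2.1). Here a set is *positive* for an almost disjoint (*a.d.*) family if it is not almost contained in a finite union of members. The family is *tight* if, given countably many positive sets, some finite union of members has infinite intersection with each of them. Our hypothesis follows from each of $\mathfrak d=\omega_1$, $\mathrm{non}(\mathcal M)=\omega_1$ and $\mathfrak b=\mathrm{non}(\mathcal N)=\omega_1$ (2.2). Thus the problems of Roitman and Fleissner have a common solution.

In § 3 we show that nothing more can be obtained from the invariants in Cichoń's diagram (3.1). We do not settle the question of Brendle and Raghavan [BR] whether $\mathfrak b=\mathfrak s=\omega_1$ suffices. A counterexample would now have to satisfy $\mathfrak s<\mathfrak s(\mathfrak{pr})$.

In § 4 we return to [BJS, 2.1]. A group of permutations of $\omega$ is *cofinitary* if each element other than the identity has finitely many fixed points. Let $\mathfrak a_g$, $\mathfrak a_p$, $\mathfrak a_e$ be the least sizes of a maximal cofinitary group, a maximal eventually different family of permutations, and a maximal eventually different family of functions. We show that, for families of size $\omega_1$, the functions in [BJS, 2.1] can be replaced by free generators of a maximal cofinitary group, apart from an unavoidable class of exceptional reals. It follows that $\mathrm{non}(\mathcal M)$, $\mathfrak a_g$, $\mathfrak a_p$, $\mathfrak a_e$ equal $\omega_1$ simultaneously (4.1). Kastermans and Zhang [KZ] had derived $\mathfrak a_g=\mathfrak a_p=\omega_1$ from the corresponding parametrized diamond.

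**Notation.** We follow [Bl] for cardinal invariants and the standard inequalities between them. $\mathcal M$ and $\mathcal N$ are the meager and null ideals. $\exists^\infty$ means "for infinitely many", and $\subseteq^*$ is inclusion modulo finite sets. Functions are identified with their graphs, and $\mathrm{fld}(p):=\mathrm{dom}(p)\cup\mathrm{rng}(p)$.

## § 1. Prelude — grids and their towers

We use $\mathfrak b=\omega_1$ only in the following standard form.

**1.1. Lemma.** *Assume $\mathfrak b=\omega_1$. There are nondecreasing unbounded functions $h_\alpha:\omega\to\omega\setminus\{0\}$, $\alpha<\omega_1$, such that:*

*(a) if $v\in\omega^\omega$ is unbounded, then $\exists^\infty k\ (h_\alpha(k)\le v(k))$ for all but countably many $\alpha$;*

*(b) for every partition of $\omega$ into finite intervals, some $h_\alpha$ is constant on infinitely many of the intervals.*

*Proof.* Let $\langle f_\alpha:\alpha<\omega_1\rangle$ be an unbounded $\le^*$-increasing sequence of strictly increasing functions. Put $h_\alpha(k):=1+\min\{n:f_\alpha(n)\ge k\}$.

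(a) Choose $g(n)\ge n$ with $v(g(n))>n$. For all but countably many $\alpha$ there are infinitely many $n$ with $f_\alpha(n)\ge g(n)$. For such $n$ we have $h_\alpha(g(n))\le n+1\le v(g(n))$.

(b) Let $i(k)$ be the index of the interval containing $k$. If $h_\alpha$ is constant on only finitely many intervals, then $h_\alpha-i$ is bounded below. By (a), applied to $\lfloor i/2\rfloor$, this cannot happen for all $\alpha$. $\square$

Fix such functions. For the rest of this section assume $\mathfrak b=\mathfrak s(\mathfrak{pr})=\omega_1$, and let $\mathcal W$ witness the second equality.

**1.2. Main Definition.** A *frame* is a pair $(r,c)$ of functions from $\omega$ to $\omega$ with $r$ finite-to-one. Its $k$-th *row* is $r^{-1}(\{k\})$, and its *cells* are the possibly empty sets
$$R_{k,j}:=\{x:r(x)=k,\ c(x)=j\}.$$

(a) The *width* of $X\subseteq\omega$ in row $k$ is $\mathrm{wd}(X,k):=\min\{j:X\cap R_{k,j}=\emptyset\}$. We call $X$ *wide* if $\mathrm{wd}(X,\cdot)$ is unbounded.

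(b) A *grid* is a frame together with a function $h:\omega\to\omega\setminus\{0\}$ tending to infinity. $X$ *fills* row $k$ of the grid if $\mathrm{wd}(X,k)\ge h(k)$.

(c) $X$ is *thin* for the grid if $\lim_k\rho(X,k)=0$, where
$$\rho(X,k):=\frac{|\{j<h(k):X\cap R_{k,j}\ne\emptyset\}|}{h(k)}.\qquad\square$$

Rows are finite. So being wide, and filling infinitely many rows, both pass from $X$ to any $Y\supseteq^*X$.

Finite sets and finite unions of thin sets are thin. Moreover,

$(*)$ *any countably many thin sets $X_i$ are almost contained in a single thin set.*

To see this, choose $k_0<k_1<\dots$ with $\rho(X_0\cup\dots\cup X_i,k)\le2^{-i}$ for $k\ge k_i$, and take $\bigcup_i\{x\in X_i:r(x)\ge k_i\}$.

The next proof begins with the block splitting argument of [KW].

**1.3. Lemma.** *There is a set $\mathcal F$ of at most $\omega_1$ frames such that any countably many infinite sets are all wide for a single member of $\mathcal F$.*

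*Proof.* Let $\mathcal F:=\{(h_\beta,\,w\circ h_\alpha):\alpha,\beta<\omega_1,\ w\in\mathcal W\}$, and let $X_i$ $(i\in\omega)$ be infinite.

Take an interval partition whose $n$-th interval meets $X_0,\dots,X_n$. Let $h_\alpha$ be constant on infinitely many of its intervals, and let $Y$ be the set of values taken on those intervals. Then $Y$ is infinite and $Y\subseteq^*h_\alpha[X_i]$ for every $i$. If $w\in\mathcal W$ splits $Y$, then $c:=w\circ h_\alpha$ splits every $X_i$.

Now take an interval partition whose $n$-th interval meets $X_i\cap c^{-1}(\{j\})$ for all $i,j\le n$. If $h_\beta$ is constant on infinitely many of these intervals, every $X_i$ is wide for $(h_\beta,c)$. $\square$

Part (a) below is Raghavan's inequality $\mathrm{cov}^*(\mathcal Z)\le\max\{\mathfrak b,\mathfrak s(\mathfrak{pr})\}$ for the density zero ideal $\mathcal Z$ [Ra], transferred to grids. We include a proof. The point of (b) is that its frame is arbitrary.

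**1.4. Main Lemma.** *For every grid there is a $\subseteq^*$-increasing sequence $\langle C_\eta:\eta<\omega_1\rangle$ of thin sets such that:*

*(a) every infinite set has infinite intersection with some $C_\eta$;*

*(b) if $X$ is wide for some frame, then $X\cap C_\eta$ is wide for that frame for all sufficiently large $\eta$.*

*Proof.* Let the grid be $(r,c,h)$. The set $O:=\{x:c(x)\ge h(r(x))\}$ is thin. For $x\notin O$ put $\pi(x):=c(x)/h(r(x))\in[0,1]$. Enumerate the rationals of $[0,1]$ as $q_0,q_1,\dots$. For $w\in\mathcal W$ and $\alpha<\omega_1$ let
$$D_{w,\alpha}:=\Big\{x\notin O:\ |\pi(x)-q_{w(r(x))}|\le\frac1{h_\alpha(r(x))}\Big\}.$$
This set is thin, since $\rho(D_{w,\alpha},k)\le 2/h_\alpha(k)+1/h(k)$. By $(*)$ there is a $\subseteq^*$-increasing sequence $\langle C_\eta:\eta<\omega_1\rangle$ of thin sets such that $O$ and each $D_{w,\alpha}$ is almost contained in some $C_\eta$.

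(a) Let $X$ be infinite. We may assume that $X\cap O=\emptyset$. Shrinking $X$, we may also assume that $r$ is one-to-one on $X$ and that $\pi$ converges along $X$, say to $z$. Choose $w\in\mathcal W$ splitting $r[X]$. If $k=r(x)$ with $x\in X$, let $v(k)$ be the largest $n\le k$ with $n\,|\pi(x)-q_{w(k)}|\le1$. For other $k$ let $v(k):=0$.

Every rational close to $z$ occurs as $q_{w(k)}$ for infinitely many $k\in r[X]$, so $v$ is unbounded. By 1.1(a) there is $\alpha$ with $\exists^\infty k\ (h_\alpha(k)\le v(k))$. Each such row $k$ contains a point of $X\cap D_{w,\alpha}$.

(b) Let $X$ be wide for a frame with cells $R'_{k,j}$, and fix $m$. There are an infinite $K\subseteq\omega$ and points $x_{k,j}\in X\cap R'_{k,j}$ for $k\in K$, $j<m$. Apply (a) to $\{x_{k,j}:k\in K\}$ for $j=0,\dots,m-1$ in turn, shrinking $K$ each time. Since the $C_\eta$ increase, we obtain an ordinal $\eta_m$ and infinitely many $k$ with $x_{k,0},\dots,x_{k,m-1}\in C_{\eta_m}$. Thus $X\cap C_\eta$ is wide whenever $\eta\ge\sup_m\eta_m$. $\square$

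A thin set may well be wide, because its width can grow much more slowly than $h$. For this reason we shall use each frame with many different functions $h$.

## § 2. Application I — a tight m.a.d. family of size $\omega_1$

The family will consist of $\omega_1$ layers, each attached to a grid. The members of a layer eventually avoid any given set in the tower of that grid, whereas each later layer lies almost inside one set of that tower. A new layer is therefore automatically a.d. from all but countably many earlier sets. Those countably many are removed explicitly, at a speed given by a scale, as in [MHD] and [PG].

**2.1. Main Theorem.** *Assume $\mathfrak b=\mathfrak s(\mathfrak{pr})=\omega_1$. Then there is a tight m.a.d. family $\mathcal A$ of size $\omega_1$. In fact, given countably many sets positive for $\mathcal A$, uncountably many members of $\mathcal A$ have infinite intersection with each of them.*

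*Proof.* Partition $\omega_1$ into $\omega_1$ stationary sets, and use this to list the frames of 1.3 as $\langle(r_\gamma,c_\gamma):\gamma<\omega_1\rangle$ so that each occurs stationarily often. *Grid $\gamma$* is $(r_\gamma,c_\gamma,h_\gamma)$. Let $R^\gamma_{k,j}$ be its cells, and let $\langle C^\gamma_\eta:\eta<\omega_1\rangle$ be given for it by 1.4.

A *selector* of grid $\gamma$ is a set $\bigcup_kR^\gamma_{k,e(k)}$, where $e(k)<h_\gamma(k)$ for all $k$. Selectors are thin. By recursion on $\xi<\omega_1$ choose selectors $T^\gamma_\xi$ such that

$$T^\gamma_\xi\cap C^\gamma_\xi\quad\text{and}\quad T^\gamma_\xi\cap T^\gamma_\zeta\ \ (\zeta<\xi)\quad\text{are finite.}\tag{1}$$

This is possible by $(*)$. The countably many sets to be avoided are almost contained in one thin set, and for all but finitely many $k$ that set misses some $R^\gamma_{k,j}$ with $j<h_\gamma(k)$.

Fix a partition $\{B_i:i\in\omega\}$ of $\omega$ into infinite sets. We define sets $A^\delta_\xi$ $(\xi<\omega_1)$ by recursion on $\delta<\omega_1$. At stage $\delta$ enumerate the countably many sets
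$$C^\gamma_\delta\ \ (\gamma<\delta),\qquad \omega\setminus A^\gamma_\xi\ \ (\gamma,\xi<\delta),\qquad \omega\setminus B_i\ \ (i\in\omega).\tag{2}$$
Let $Z^\delta_n$ be the intersection of the first $n$ of them. For every $\xi<\omega_1$ put
$$A^\delta_\xi:=\big\{x\in T^\delta_\xi:\ x\in Z^\delta_{h_\xi(r_\delta(x))}\big\}.$$
Since $h_\xi\circ r_\delta$ tends to infinity, $A^\delta_\xi$ is almost contained in each set listed in (2).

Let $\mathcal A$ consist of the $B_i$ and of those $A^\delta_\xi$ which are infinite.

**Claim 1.** *The sets $B_i$ and $A^\delta_\xi$ have pairwise finite intersections.*

*Proof.* The $B_i$ are dealt with by (2), and two sets with the same upper index by (1). Consider $A^\gamma_\xi$ and $A^\delta_\zeta$ with $\gamma<\delta$. If $\xi<\delta$, use (2). If $\xi\ge\delta$, then
$$A^\delta_\zeta\subseteq^*C^\gamma_\delta\subseteq^*C^\gamma_\xi,$$
and the last set has finite intersection with $T^\gamma_\xi\supseteq A^\gamma_\xi$. $\square$

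Now let $X_i$ $(i\in\omega)$ be positive for $\mathcal A$.

**Claim 2.** *There is $\delta<\omega_1$ such that, for all $i$ and $n$, the set $X_i\cap Z^\delta_n$ fills infinitely many rows of grid $\delta$.*

*Proof.* For each $i$ there is a countable family $\mathcal Y_i$ of infinite subsets of $X_i$ such that

$$\text{every finite union of members of }\mathcal A\text{ is a.d. from some }Y\in\mathcal Y_i.\tag{3}$$

Indeed, if $X_i$ has infinite intersection with infinitely many members of $\mathcal A$, take a countably infinite set of these intersections. Otherwise remove from $X_i$ the finitely many members in question, and let $\mathcal Y_i$ consist of the remainder.

Put $\mathcal Y:=\bigcup_i\mathcal Y_i$, and choose $(r,c)\in\mathcal F$ for which all members of $\mathcal Y$ are wide. Width will refer to this frame.

Let $F\subseteq\omega_1$ be finite. Applying 1.4(b) $|F|$ times, and using that $\mathcal Y$ is countable, we find $\eta(F)<\omega_1$ such that
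$$Y_F:=Y\cap\bigcap_{\gamma\in F}C^\gamma_{\eta(F)}$$
is wide for every $Y\in\mathcal Y$. By 1.1(a) there is $\alpha(F)<\omega_1$ such that
$$\forall\alpha\ge\alpha(F)\ \ \forall Y\in\mathcal Y\ \ \exists^\infty k\ \ \big(h_\alpha(k)\le\mathrm{wd}(Y_F,k)\big).\tag{4}$$

There is a club of $\delta$ such that $\eta(F),\alpha(F)<\delta$ for all finite $F\subseteq\delta$. Choose $\delta$ in this club with $(r_\delta,c_\delta)=(r,c)$.

Fix $i$ and $n$. By (2), there are a finite $F\subseteq\delta$ and a finite union $A$ of members of $\mathcal A$ such that
$$Z^\delta_n\supseteq^*\bigcap_{\gamma\in F}C^\gamma_\delta\setminus A.$$
By (3), take $Y\in\mathcal Y_i$ a.d. from $A$. As $\eta(F)<\delta$, we have $Y_F\subseteq^*X_i\cap Z^\delta_n$. As $\alpha(F)<\delta$, (4) says that $Y_F$ fills infinitely many rows of grid $\delta$. $\square$

*End of the proof of the theorem.* Fix $\delta$ as in Claim 2. Let $v_i(k)$ be the largest $n\le k$ such that $X_i\cap Z^\delta_n$ fills row $k$ of grid $\delta$, and let $v_i(k):=0$ if there is none. Each $v_i$ is unbounded. By 1.1(a), all but countably many $\xi$ satisfy
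$$\forall i\ \ \exists^\infty k\ \ \big(h_\xi(k)\le v_i(k)\big).$$

For such $\xi$, $i$ and $k$, the set $X_i\cap Z^\delta_{h_\xi(k)}$ fills row $k$. It therefore meets the cell which $T^\delta_\xi$ selects from that row, and any point of this intersection belongs to $X_i\cap A^\delta_\xi$. Hence $A^\delta_\xi$ has infinite intersection with every $X_i$.

This proves the second assertion. An infinite set which is not positive also has infinite intersection with a member of $\mathcal A$. So $\mathcal A$ is an infinite m.a.d. family of size at most $\omega_1$, hence of size exactly $\omega_1$. $\square$

**2.2. Corollary.** *There is a tight m.a.d. family of size $\omega_1$ under each of the following hypotheses:*

*(i) $\mathrm{non}(\mathcal M)=\omega_1$, in particular if there is a Luzin set;*

*(ii) $\mathfrak b=\mathrm{non}(\mathcal N)=\omega_1$;*

*(iii) $\mathfrak d=\omega_1$ (Pelayo-Gómez [PG]).*

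*Proof.* We have $\mathfrak b\le\mathfrak d,\mathrm{non}(\mathcal M)$, and an uncountable subset of a Luzin set is nonmeager. So it suffices to check that the usual upper bounds for $\mathfrak s$ also bound $\mathfrak s(\mathfrak{pr})$.

For a fixed infinite $X$, the functions splitting $X$ form a comeager subset of $\omega^\omega$. This set also has measure one in the product measure which gives the value $j$ weight $2^{-j-1}$. Hence $\mathfrak s(\mathfrak{pr})\le\mathrm{non}(\mathcal M),\mathrm{non}(\mathcal N)$.

Next fix $\nu\in\omega^\omega$ splitting $\omega$. Given $f\in\omega^\omega$, put $m_0:=0$ and $m_{n+1}:=m_n+f(m_n)+1$, and let $w_f$ have the value $\nu(n)$ on $[m_n,m_{n+1})$. If $f$ eventually dominates $k\mapsto\min(X\setminus k)$, then $X$ meets all but finitely many of these intervals, so $w_f$ splits $X$. Hence $\mathfrak s(\mathfrak{pr})\le\mathfrak d$. $\square$

*Remark.* Cases (i) and (ii) go beyond (iii). Adding $\omega_2$ Cohen reals to a model of $CH$ gives (i) with $\mathfrak d=\omega_2$. Adding $\omega_2$ random reals afterwards gives (ii) with $\mathfrak d=\mathrm{non}(\mathcal M)=\omega_2$.

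## § 3. Interlude — the limits of the hypothesis

For the ten invariants of Cichoń's diagram, 2.2 is best possible.

**3.1. Theorem.** *Assume that ZFC is consistent, and let $\mathcal C$ be a set of invariants from Cichoń's diagram. Then ZFC proves*

$$\text{“if all members of }\mathcal C\text{ equal }\omega_1\text{, then }\mathfrak a=\omega_1\text{”}$$

*if and only if $\mathcal C$ contains one of $\mathfrak d$, $\mathrm{non}(\mathcal M)$, $\mathrm{cof}(\mathcal M)$, $\mathrm{cof}(\mathcal N)$, or contains both $\mathfrak b$ and $\mathrm{non}(\mathcal N)$.*

*Proof.* Sufficiency follows from 2.2. If the condition fails, then $\mathcal C$ consists of additivity and covering numbers and at most one of $\mathfrak b$, $\mathrm{non}(\mathcal N)$.

Suppose $\mathfrak b\notin\mathcal C$. In the Laver model, $\mathrm{cov}(\mathcal N)=\mathrm{non}(\mathcal N)=\omega_1$ and $\mathfrak b=\omega_2$ [JS]. So all members of $\mathcal C$ equal $\omega_1$ there, while $\mathfrak a\ge\mathfrak b=\omega_2$.

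Suppose $\mathrm{non}(\mathcal N)\notin\mathcal C$. As $\mathfrak b,\mathrm{cov}(\mathcal M),\mathrm{cov}(\mathcal N)\le\mathfrak r\le\mathfrak u$ [Bl], all members of $\mathcal C$ are at most $\mathfrak u$. Guzmán and Kalajdzievski [GK] proved the consistency of $\omega_1=\mathfrak u<\mathfrak a$, without large cardinals. $\square$

*Remark.* In 2.1 the assumption $\mathfrak b=\omega_1$ is necessary, and it is not sufficient [Sh1]. Also $\omega_1$ cannot be replaced by $\omega_2$, since $\mathfrak b=\mathfrak d=\omega_2<\mathfrak a$ is consistent [Sh2].

What remains is the distance between $\mathfrak s$ and $\mathfrak s(\mathfrak{pr})$. Raghavan [Ra] proved them equal under a stick-type principle. By 2.1, a positive answer to the following would settle the question of [BR].

**3.2. Question.** *Does $\mathfrak b=\mathfrak s=\omega_1$ imply $\mathfrak s(\mathfrak{pr})=\omega_1$?*

## § 4. Application II — cofinitary groups in the Hechler extension

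Given a group $G$ of permutations of $\omega$, call a partial function from $\omega$ to $\omega$ *$G$-covered* if it is contained in the union of finitely many elements of $G$ and finitely many constant functions. If $G$ is cofinitary, such a function has infinite intersection with only finitely many elements of $G$. So the exception in (b) below cannot be avoided.

**4.1. Theorem.** *The following are equivalent.*

*(a) $\mathrm{non}(\mathcal M)=\omega_1$.*

*(b) There are permutations $g_\alpha$ $(\alpha<\omega_1)$ freely generating a cofinitary group $G$ such that, for every partial function $f$ which is not $G$-covered, the set $\{\alpha:f\cap g_\alpha\text{ is finite}\}$ is countable.*

*(c) $\mathfrak a_g=\omega_1$.*

*(d) $\mathfrak a_p=\omega_1$.*

*(e) $\mathfrak a_e=\omega_1$.*

**4.2. Corollary.** *After adding one Hechler real, 4.1(b) holds, there is a tight m.a.d. family of size $\omega_1$, and $\mathfrak a=\mathfrak a_e=\mathfrak a_p=\mathfrak a_g=\omega_1$.*

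*Proof.* The extension satisfies $\mathrm{non}(\mathcal M)=\omega_1$ by [BJS, 2.5]. Apply 2.2 and 4.1. $\square$

**4.3. Corollary.** *If $2^\omega\le\omega_2$, then $\mathfrak a\le\mathrm{non}(\mathcal M)=\mathfrak a_e=\mathfrak a_p=\mathfrak a_g$.*

*Proof.* Each of these cardinals is $\omega_1$ or $2^\omega$. Apply 2.2 and 4.1. $\square$

*Proof of Theorem 4.1.* We have $\mathrm{non}(\mathcal M)\le\mathfrak a_e$ by Bartoszyński's characterization of $\mathrm{non}(\mathcal M)$ (see [Bl]), and $\mathrm{non}(\mathcal M)\le\mathfrak a_p,\mathfrak a_g$ by [BSZ]. So each of (c), (d), (e) implies (a).

Assume (b). Every infinite partial function then has infinite intersection with an element of $G$ or with a constant function. Hence $G$ together with the constant functions is a maximal eventually different family. Also every permutation agrees infinitely often with an element of $G$. So $G$ is maximal both as an eventually different family of permutations and as a cofinitary group. This gives (c), (d) and (e).

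It remains to derive (b) from (a). We start with a version of the usual extension argument for cofinitary groups (cf. [Zh], [KZ]).

Let $H$ be a cofinitary group. A *word* is an expression
$$\sigma=u_lx^{\varepsilon_l}\cdots u_1x^{\varepsilon_1}u_0\qquad(l\ge1,\ u_i\in H,\ \varepsilon_i=\pm1)$$
in which $u_i\ne\mathrm{id}$ whenever $0<i<l$ and $\varepsilon_i\ne\varepsilon_{i+1}$. The words are the normal forms of the elements of $H*\langle x\rangle$ outside $H$. Call $\sigma$ *cyclic* if $u_0=\mathrm{id}$ and the concatenation $\sigma\sigma\sigma$ is again a word. Every element of $H*\langle x\rangle$ is conjugate to an element of $H$ or to a cyclic word.

For a partial injection $p$, let $\sigma[p]$ be the partial injection obtained by substituting $p$ for $x$. Note that $|\sigma[p]|\le|p|$.

Let $p$ be a finite injection and $Q\subseteq\omega$ finite. Let $E\subseteq H$ be finite, contain $\mathrm{id}$, and be closed under inverses. A pair $(a,b)$ with $a\notin\mathrm{dom}(p)$ and $b\notin\mathrm{rng}(p)$ is *admissible* for $(p,E,Q)$ if its two coordinates can be named $y,z$ so that
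$$u(z)\notin\mathrm{fld}(p)\cup\{y\}\cup Q\quad(u\in E),\qquad u(z)\ne z\quad(u\in E\setminus\{\mathrm{id}\}).\tag{5}$$
For any $a\notin\mathrm{dom}(p)$, all but finitely many $b$ give an admissible pair. The same holds with the roles of domain and range exchanged.

**Claim.** *Let $(a,b)$ be admissible, put $p':=p\cup\{(a,b)\}$, and let $\sigma$ be a word with all $u_i\in E$. Then no pair in $\sigma[p']\setminus\sigma[p]$ belongs to $Q\times Q$. If $\sigma$ is cyclic, $\sigma[p']$ and $\sigma[p]$ have the same fixed points.*

*Proof.* Computing a value of $\sigma[p']$ involves $l$ applications of $p'$ or its inverse, which we call moves. Suppose that move $i<l$ uses the new pair and arrives at $z$. The next move starts at $u_i(z)$, so $u_i(z)\in\mathrm{fld}(p)\cup\{y,z\}$. By (5), $u_i=\mathrm{id}$. The only occurrence of $z$ in $p'$ is as one coordinate of the new pair. So the next move reverses the previous one, and $\varepsilon_{i+1}=-\varepsilon_i$. This contradicts the definition of a word. Symmetrically, no move $i>1$ starts at $z$.

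Thus the new pair can be used only by a first move starting at $z$ or by a last move arriving at $z$. A pair in $\sigma[p']\setminus\sigma[p]$ therefore has $u_0^{-1}(z)$ or $u_l(z)$ as a coordinate, and these points lie outside $Q$.

If $\sigma$ is cyclic and $m$ is a new fixed point, the computation of $(\sigma\sigma\sigma)[p']$ at $m$ uses the new pair in its middle third. We have just seen that this is impossible. $\square$

*Continuation of the proof of the theorem.* Assume (a). Then $\mathfrak b=\omega_1$, so the functions $h_\alpha$ of 1.1 are available. Put $s_n:=(n+2)^2$, and choose integers $N_n$ recursively with
$$N_n>(3n+4)s_n+2n(n+1)\sum_{m<n}N_m.\tag{6}$$

An *$n$-block* is an injection $t$ of size $N_n$ with $\mathrm{fld}(t)\subseteq\omega\setminus n$. The sequences $\langle t(n):n\in\omega\rangle$ in which each $t(n)$ is an $n$-block form a copy of the Baire space. For any infinite partial injection $q$, comeagerly many of them satisfy $\exists^\infty n\ (t(n)\subseteq q)$. Let $\{t_\gamma:\gamma<\omega_1\}$ be a nonmeager set of such sequences. Then

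$$\text{for any infinite partial injections }q_i\ (i\in\omega)\text{ there is }\gamma\text{ with }\ \forall i\ \exists^\infty n\ (t_\gamma(n)\subseteq q_i).\tag{7}$$

We construct $g_\delta$ by recursion. Write $G_\delta$ for the group generated by $\{g_\beta:\beta<\delta\}$. Once $G_\delta$ is known, fix an enumeration $\langle u^\delta_i:i\in\omega\rangle$ of it, repetitions allowed. We require:

(A) $G_{\delta+1}$ is cofinitary and is the free product of $G_\delta$ with the infinite cyclic group generated by $g_\delta$.

(B) If $\gamma\le\delta$ and $u\in G_{\delta+1}\setminus G_\delta$, then $|u\cap t_\gamma(n)|\le s_n$ for all but finitely many $n$.

(C) If $\gamma\le\delta$, then for all but finitely many $n$ the following holds: if $t_\gamma(n)$ is disjoint from $u^\gamma_i$ for all $i<h_\delta(n)$, then $g_\delta\cap t_\gamma(n)\ne\emptyset$.

As in [PG], the objects built before stage $\gamma$ are handled by a scale, and those built afterwards are kept small relative to an object chosen for $\gamma$.

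At stage $\delta$ choose increasing finite sets $E_n$ with union $G_\delta$, and increasing finite sets $F_n$ with union $\delta+1$. Each $E_n$ is to contain $\mathrm{id}$ and be closed under inverses, and for every $n$ we demand:

1. $|E_n|\le n+1$ and $|F_n|\le n$;
2. no $u\in E_n\setminus\{\mathrm{id}\}$ has a fixed point $\ge n$;
3. for $\gamma\in F_n$, $\ E_n\cap G_\gamma\subseteq\{u^\gamma_i:i<h_\delta(n)\}$;
4. for $\gamma\in F_n$ and $u\in E_n\setminus G_\gamma$, $\ |u\cap t_\gamma(n)|\le s_n$.

By (A) and (B) at earlier stages, any fixed pair of finite sets meets these demands for all large $n$. So it suffices to start from $\{\mathrm{id}\}$ and $\emptyset$ and to enlarge the sets slowly. Put
$$Q_n:=\bigcup\{\mathrm{fld}(t_\gamma(m)):\gamma\in F_n,\ m<n\},\qquad\text{so that}\qquad |Q_n|\le2n\sum_{m<n}N_m.$$

We build $g_\delta$ from the empty function in $\omega$ steps. During step $n$, pairs are added one at a time, each admissible for $(p,E_n,Q_n)$, where $p$ is the current approximation and $H=G_\delta$. First put $n$ into the domain and into the range, if it is not already there. Then, for each $\gamma\in F_n$ in turn, add an admissible pair from $t_\gamma(n)$ if there is one.

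The union $g_\delta$ is a permutation. Step $n$ adds at most $n+2$ pairs, so the approximation $p_n$ reached at its end has size at most $s_n$.

*Verification of (A).* By the Claim, a cyclic word gains no fixed points once its coefficients lie in $E_n$. Hence every nontrivial element of $G_\delta*\langle x\rangle$ evaluates to a permutation with finitely many fixed points.

*Verification of (B).* Write $u=\sigma[g_\delta]$. Let $n$ be so large that $\gamma\in F_n$ and the coefficients of $\sigma$ lie in $E_n$. For $n'>n$ we have $t_\gamma(n)\subseteq Q_{n'}\times Q_{n'}$. So the Claim gives $u\cap t_\gamma(n)\subseteq\sigma[p_n]$, and the latter set has size at most $s_n$.

*Verification of (C).* Suppose that $\gamma\in F_n$ and that $t_\gamma(n)$ is disjoint from $u^\gamma_i$ for all $i<h_\delta(n)$. Let $p$ be the approximation at the moment when $\gamma$ is considered in step $n$. We count the pairs $(a,b)\in t_\gamma(n)$ which fail to be admissible with $z=b$.

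- At most $s_n$ have $a\in\mathrm{dom}(p)$.
- At most $(n+1)(2s_n+|Q_n|)$ have $u(b)\in\mathrm{fld}(p)\cup Q_n$ for some $u\in E_n$.
- None has $u(b)=b$ for some $u\in E_n\setminus\{\mathrm{id}\}$, by demand 2.
- If $u(b)=a$ with $u\in E_n$, then $(a,b)\in u^{-1}\in E_n$. By demand 3 and our supposition, $u^{-1}\notin G_\gamma$. By demand 4 there are at most $(n+1)s_n$ such pairs.

By (6), the total is less than $N_n$. So a pair from $t_\gamma(n)$ is added.

This completes the recursion. Let $G:=\bigcup_\delta G_\delta$, and suppose that $f$ is not $G$-covered. There are infinite injections $q_i\subseteq f$ $(i\in\omega)$ such that every finite union of elements of $G$ is a.d. from some $q_i$. Indeed, if $f\cap u$ is infinite for infinitely many $u\in G$, use such intersections. Otherwise remove those finitely many $u$ from $f$. The remainder has infinite range, so it contains an infinite injection, and this injection is a.d. from every element of $G$.

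Choose $\gamma$ for the $q_i$ by (7). Let $v(n)$ be the largest $m\le n$ with
$$t_\gamma(n)\subseteq f\setminus\bigcup_{j<m}u^\gamma_j,$$
and let $v(n):=0$ if there is none. Given $m$, some $q_i$ is a.d. from $\bigcup_{j<m}u^\gamma_j$, and $q_i$ contains $t_\gamma(n)$ for infinitely many $n$. Since $\mathrm{fld}(t_\gamma(n))\subseteq\omega\setminus n$, it follows that $v$ is unbounded.

By 1.1(a), for all but countably many $\delta\ge\gamma$ there are infinitely many $n$ with $h_\delta(n)\le v(n)$. For all but finitely many of these $n$, (C) provides a pair in $g_\delta\cap t_\gamma(n)\subseteq g_\delta\cap f$. Hence $g_\delta\cap f$ is infinite, and (b) holds. $\square$
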